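\documentclass[letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,booktabs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{blackbox}{Black Box}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\EQ}{\mathsf{EQ}}
\newcommand{\Split}{\mathsf{Split}}
\newcommand{\Template}{\mathsf{Template}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Van}{Van}
\DeclareMathOperator{\tw}{tw}

\title{Beating Treewidth: Fast Approximate Counting of Sparse Patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how fast one can estimate the number of copies of a $k$-edge pattern $H$ in an $n$-vertex graph. Algorithms based on tree decompositions take $n^{\Omega(k)}$ time for the hardest patterns, with or without fast matrix multiplication. We compute a $(1\pm\eps)$-approximation for every fixed $H$ in time
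\[
\eps^{-2}\,n^{O(k/\sqrt{\log k})}.
\]
Exact counting, for example of $k$-cycles, costs another factor of $(\log\log k)^2$ in the exponent. The algorithms also solve binary constraint satisfaction problems, and so disprove Marx's conjecture that treewidth cannot be beaten. For a pattern of bounded degree with $h$ vertices and $t$ copies, we reduce the sampling bound $n^h/t$ to an arbitrarily small power of itself, times a polynomial in $n$ whose degree does not depend on $h$.

On Boolean inputs, the method decides satisfiability of $m$-gate circuits in time $2^{O(m/\sqrt{\log m})}$. For formulas of linear size, this removes the $\poly(\log\log m)$ factor from the exponent reported for the recent refutations of the Exponential Time Hypothesis. Our proofs do not use those refutations. The main tool is a Vandermonde identity in characteristic two.
\end{abstract}

\tableofcontents

\section{Introduction}

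Let $H$ be a fixed pattern with $h$ vertices and $k$ edges, and let $G$ be an $n$-vertex graph that contains $t$ copies of $H$. Testing random $h$-tuples of vertices estimates $t$ in time about $n^h/t$. For triangles, T\v{e}tek~\cite{Tet22} improved on this using fast matrix multiplication. Censor-Hillel, Even and Vassilevska Williams~\cite{CEV24} sharpened his bound, extended it to cycles of every fixed length, and asked for the best such algorithm for a general pattern.

Two reductions show where the difficulty lies. Dell, Lapinskas and Meeks~\cite{DLM22} reduce approximate counting to \emph{colorful detection}, in which each vertex of $H$ must be mapped into its own prescribed subset of $V(G)$. The reduction of~\cite{CEV25} uses only instances in which the product of the subset sizes is about $n^h/t$. It therefore remains to understand colorful detection.

The standard algorithm for this problem is dynamic programming over a tree decomposition, in time $O(n^{\tw(H)+1})$; see~\cite{AYZ95}. In terms of the number of edges, Curticapean, Dell and Marx~\cite{CDM17} obtain $n^{0.174k+o(k)}$, even for exact counting. Better decompositions of sparse graphs~\cite{Gas26} and fast matrix multiplication can only change the constant, because cubic expanders have treewidth $\Theta(k)$. Marx~\cite{Mar10} conjectured that no class of patterns of unbounded treewidth admits colorful detection in time $f(H)\,n^{o(\tw(H))}$.

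\begin{center}
\emph{Can every $k$-edge pattern be counted, even approximately, in time $n^{o(k)}$?}
\end{center}

The main evidence for the conjecture came from the Exponential Time Hypothesis (ETH). OpenAI~\cite{Ope26} and Anthropic~\cite{Ant26} recently announced that ETH is false. As reported in~\cite{ALPPW26}, they solve 3SAT on $r$ variables in time $\exp(r\poly(\log\log r)/\sqrt{\log r})$. This statement does not by itself answer the question. A copy of $H$ is described by $O(k\log n)$ bits, but a circuit that checks it has to contain the graph $G$, and so has size $n^{\Omega(1)}$ in general.

There is an analogous question about the dependence on $t$. For large cliques, the algorithm of~\cite{CEV25} takes time about $(n^h/t)^{\omega/3}$, where $\omega$ is the matrix multiplication exponent.

\begin{center}
\emph{For large sparse patterns, how small a power of $n^h/t$ suffices?}
\end{center}

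\subsection{Our Contribution}

Throughout, $H$ has $k\ge4$ edges and no isolated vertices. The graphs $G$ and $H$ are loopless, and are either both directed or both undirected. Copies need not be induced. The letter $c$ denotes an absolute constant, and $O_H(\cdot)$ hides a factor that depends only on $H$.

\begin{theorem}[Approximating the Number of Copies]\label{thm:main}
There is a randomized algorithm that, given $H$, $G$ and $\eps\in(0,1/2]$, outputs $\hat t$ with $\Pr[\,|\hat t-t|\le\eps t\,]\ge1-1/n^2$ in time
\[
O_H\bigl(\eps^{-2}\,n^{ck/\sqrt{\log k}}\bigr).
\]
\end{theorem}

Our second theorem shows that any positive power of the sampling bound suffices.

\begin{theorem}[Dependence on the Number of Copies]\label{thm:sensitive}
For all $\Delta\ge1$ and $\delta\in(0,1)$ there is a constant $c_0=c_0(\Delta,\delta)$ with the following property. For every fixed $H$ of maximum degree at most $\Delta$ and every constant $\eps>0$, a randomized algorithm outputs, with probability at least $1-1/n^2$, a $(1\pm\eps)$-approximation of $t$ within time
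\[
O_H\bigl(n^{c_0}\,(n^h/\max\{t,1\})^{\delta}\bigr).
\]
\end{theorem}

With a slightly larger exponent we can count exactly. This is of interest already for $k$-cycles, which are $\#\mathsf{W}[1]$-hard to count exactly~\cite{FG04}.

\begin{theorem}[Exact Counting]\label{thm:exact}
A deterministic algorithm computes $t$ in time $O_H\bigl(n^{ck(\log\log k)^2/\sqrt{\log k}}\bigr)$. Within the same time, one can count the solutions of any system of $k$ binary constraints over a domain of size $n$.
\end{theorem}

Applied to cubic expanders, the second statement disproves Marx's conjecture. The algorithm behind Theorem~\ref{thm:main} also applies to Boolean instances.

\begin{corollary}\label{cor:sat}
Satisfiability of circuits with $m$ gates of fan-in at most two can be decided by a randomized algorithm in time $2^{O(m/\sqrt{\log m})}$.
\end{corollary}

\begin{table}[ht]
\centering
\begin{tabular}{lll}
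\toprule
\textbf{Method} & \textbf{Output} & \textbf{Runtime}\\
\midrule
Sampling & estimate & $n^h/t$\\
Tree decompositions \cite{AYZ95,DLM22} & estimate & $n^{\tw(H)+1}$\\
\cite{CDM17} & exact count & $n^{0.174k+o(k)}$\\
\midrule
Theorem~\ref{thm:main} & estimate & $n^{O(k/\sqrt{\log k})}$\\
Theorem~\ref{thm:sensitive} (bounded degree) & estimate & $n^{c_0}(n^h/t)^\delta$\\
Theorem~\ref{thm:exact} & exact count & $n^{O(k(\log\log k)^2/\sqrt{\log k})}$\\
\bottomrule
\end{tabular}
\caption{Running times for fixed $H$ and $\eps$, up to polylogarithmic factors.}
\end{table}

\paragraph{Scope and closest work.}
Our bounds are asymptotic in $k$. They give no improvement for small patterns, for patterns of small treewidth, or for cliques.

The closest works are the two refutations of ETH, which we know only through the account in~\cite{ALPPW26}. Corollary~\ref{cor:sat} improves the bound reported there for formulas with a linear number of clauses. We claim no improvement for dense formulas. The saving in Theorem~\ref{thm:exact} has the same form as theirs, and their methods may yield that theorem as well. A refutation of the $k$-Clique Hypothesis is cited in~\cite{JMN26}; we have not seen it, and cannot compare with it.

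\subsection{Technical Overview}

A tree decomposition evaluates a large sum by cutting it along one fixed family of separators. One can do better by writing the sum as several terms, each of low rank across a different cut. This idea appears in Hrube\v{s}'s work on sums of squares~\cite{Hru24}. It also underlies the hyperclique algorithm of~\cite{ALPPW26} (see also~\cite{Fis26,CIMY26}), whose authors note that~\cite{Ope26} uses a related decomposition of the identity matrix. Our contribution is the particular decomposition in part II below.

\paragraph{I. The Template.}
We express the problem as a network of tables joined by $N$ one-bit wires, and spread the tables over the $K=2^d$ points of a cube. The wires are grouped into \emph{bundles}, each joining every point $v$ to $v+s$ for some shift $s$. A coordinate cut of the cube meets about half of the wires. We write each bundle as a short sum of functions whose rank across a typical coordinate cut is only $2^{O(K/\sqrt d)}$. After choosing one summand for every bundle, we cut along the coordinates that are cheapest for that choice. This takes time $2^{O(N/\sqrt d)}$, and we can afford $d=\Theta(\log k)$.

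\paragraph{II. Splitting a Bundle Modulo Two.}
Encode the bits at the ends of a bundle by a subset $I$ of a cube, and let $b_\xi(I)$ be the imbalance of $I$ across the hyperplane orthogonal to $\xi$. We use the polynomial
\[
\prod_{\xi\ne0}\langle\xi,z\rangle^{\,b_\xi(I)^2}
\]
over $\F_2$. At a Boolean point $z$, it tests all wires of the corresponding bundle at once. By Parseval's identity its degree is $O(K^2)$, so in each monomial a typical variable has exponent $O(K^2/d)$.

In characteristic two, this polynomial is a Vandermonde determinant up to a factor independent of $I$. It follows that the coefficient of a monomial with exponent $w$ in $z_j$ has rank across the $j$th cut bounded, up to a negligible factor, by the number of integer partitions of size at most $w$. This number is $2^{O(\sqrt w)}$, as required. The expansion is modeled on the operator product expansion of a free boson, but the proof needs only elementary symmetric polynomials. Choosing a cut from a variable of small exponent follows Croot, Lev and Pach~\cite{CLP17}.

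\paragraph{III. Splitting a Bundle Over the Integers.}
Counting modulo two suffices for detection, and hence for approximate counting. For exact counting we use a different polynomial, built from minors of a Kronecker product of shear matrices. Its degree is small because most points of the cube lie within $O(\sqrt d)$ of the middle layer.

\paragraph{Roadmap.}
Section~\ref{sec:template} presents the template, with the splitting of a bundle as a black box. Section~\ref{sec:application} derives the results above. Sections~\ref{sec:two} and~\ref{sec:integers} implement the black box. Section~\ref{sec:lower} shows that no decomposition along coordinate cuts can save more than a factor of $O(\sqrt d)$ in the exponent.

\subsection{Preliminaries}

Logarithms are to base two, and $n\ge2$. For an integer $d\ge2$, put
\[
Q=\F_2^d,\qquad K=|Q|=2^d,\qquad \Sigma=\{0,1\}^2.
\]
We call the points of $Q$ \emph{cells}. For $L\subseteq[d]$, an \emph{$L$-subcube} is a subset of $Q$ obtained by fixing the coordinates in $L$. For an exponent vector $a\in\mathbb Z_{\ge0}^d$, let $a(L)=\sum_{j\in L}a_j$.

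For $f:\Sigma^Q\to\F$ and $C\subseteq Q$, view $f(\sigma)$ as a matrix with rows indexed by $\sigma_C$ and columns indexed by $\sigma_{Q\setminus C}$. Its rank is denoted $\rk_C(f)$. A \emph{product across $C$} is a function of the form $g(\sigma_C)\,g'(\sigma_{Q\setminus C})$.

We use two reductions from approximate counting to detection. In both, the input is an $h$-partite $h$-uniform hypergraph with parts of size $n$ and an unknown number $t'$ of hyperedges. It is accessed through an oracle that receives a subset $U_p$ of each part $p$ and reports whether $\prod_pU_p$ contains a hyperedge.

\begin{theorem}[\cite{DLM22}]\label{thm:dlm}
With probability at least $1-1/n^4$, one can $(1\pm\eps)$-approximate $t'$ using $T=(h\log n)^{O(h)}/\eps^2$ queries and $O(nT)$ further time.
\end{theorem}

\begin{theorem}[\cite{CEV25}]\label{thm:cev}
For constant $h$ and $\eps$, with probability at least $1-1/n^4$, one can $(1\pm\eps)$-approximate $t'$ using $\poly(\log n)$ queries and $\tilde O(n^2)$ further time, where every query satisfies $\prod_p|U_p|=\tilde O(n^h/\max\{t',1\})$.
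\end{theorem}

We also use two standard facts. A nonzero multilinear polynomial of degree $K$ over $\F_2$ is nonzero at a uniformly random point with probability at least $2^{-K}$. The number of partitions of an integer $r\ge0$ is at most $e^{\pi\sqrt{2r/3}}\le2^{4\sqrt r}$ \cite[Theorem 14.5]{Apo76}.

Both implementations of the black box rely on the next claim.

\begin{claim}[Extracting a Coefficient]\label{claim:extract}
Let $W(z;\sigma)=\sum_aW_a(\sigma)z^a$ have degree at most $D$ in $z_1,\dots,z_d$, where $W_a:\Sigma^Q\to\F$. Fix $C\subseteq Q$, $L\subseteq[d]$ and an integer $w\le D$, and replace $z_j$ by $\tau z_j$ for all $j\in L$. Suppose that, modulo $\tau^{w+1}$, the result is a sum of $R$ products across $C$ whose factors take values in $\F(z)[[\tau]]$. Then $\rk_C(W_a)\le(D+1)^{d+1}R$ whenever $a(L)=w$.
\end{claim}

\begin{proof}
The coefficient of $\tau^w$ in one such product has rank at most $w+1$. Hence the matrix $\sum_{a(L)=w}W_az^a$ has rank at most $(w+1)R$ over $\F(z)$. Its larger minors vanish identically, so the same bound holds for its value at any point over an extension of $\F$. By interpolation on a grid, each $W_a$ with $a(L)=w$ is a linear combination of $(D+1)^d$ such values. Rank is subadditive and is unchanged by field extension.
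\end{proof}

\section{The Template}\label{sec:template}

\paragraph{Organization.}
We state a general theorem about networks and the black box it needs. We then describe the algorithm and prove the theorem from three lemmas. Two of them are proved at the end of this section, and the third in Sections~\ref{sec:two} and~\ref{sec:integers}.

\begin{definition}[Network]
A \emph{network} is a nonempty multigraph without loops or isolated nodes. Its edges are called \emph{wires}. Each node has a table that accepts or rejects each assignment of bits to its incident wires. A \emph{solution} is an assignment of bits to all wires that every node accepts. We write $N$ for the number of wires and $B$ for the maximum degree.
\end{definition}

\begin{theorem}[Solving a Network]\label{thm:network}
Given a network and an integer $d\ge2$, one can do the following.
\begin{enumerate}
\item Decide whether a solution exists in time $2^{O(N/\sqrt d+8^dB)}$. The algorithm is randomized, has no false positives, and errs with probability at most $1/2$.
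\item Count the solutions deterministically in time $2^{O(N\log^2d/\sqrt d+8^dB)}$.
\end{enumerate}
\end{theorem}

Write $\sigma\in\Sigma^Q$ as $(x_v,y_v)_{v\in Q}$. The \emph{bundle with shift $s\in Q$} is the function
\[
\EQ_s(\sigma)=\prod_{v\in Q}[\,x_v=y_{v+s}\,].
\]
It represents $K$ wires, one from each cell $v$ to the cell $v+s$.

\begin{blackbox}[$\Split(d)$ over $\F\in\{\F_2,\mathbb Q\}$]
The parameters are an integer $D\le3K^2$ and concave nondecreasing functions $\phi_1,\dots,\phi_d$ on $[0,\infty)$.
\begin{description}
\item[Input:] An integer $d\ge2$.
\item[Output:] The coefficients of a polynomial $W(z;\sigma)=\sum_aW_a(\sigma)z^a$ of degree at most $D$ in $z_1,\dots,z_d$. They are computed in time $2^{O(K)}$, are integers if $\F=\mathbb Q$, and satisfy:
\begin{enumerate}
\item $W(s;\sigma)=\EQ_s(\sigma)$ for every $s\in\{0,1\}^d$.
\item $\rk_C(W_a)\le2^{\phi_\ell(a(L))}$ for every $a$ and every $L$-subcube $C$ with $|L|=\ell\ge1$.
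\end{enumerate}
\end{description}
The \emph{width} of the black box is $\rho=\max_{1\le\ell\le d}\min\{\phi_\ell(\ell D/d),\,2K/2^\ell\}$.
\end{blackbox}

Since $D\le3K^2$, we have $(D+1)^{d+1}=2^{O(d^2)}$. In particular, $W$ has $2^{O(d^2)}$ monomials.

\begin{lemma}[Implementations]\label{lem:split}
The black box can be implemented with width $O(K/\sqrt d)$ over $\F_2$, and with width $O(K\log^2d/\sqrt d)$ over $\mathbb Q$.
\end{lemma}

\begin{lemma}[Forming Bundles]\label{lem:bundles}
Given a network and $d$, one can find an integer $M\le2N/K+K^2B$, shifts $s^1,\dots,s^M$, and tables $F_v:\Sigma^M\to\{0,1\}$ for $v\in Q$, such that the number of solutions equals
\begin{equation}\label{eq:value}
\sum_{\sigma^1,\dots,\sigma^M\in\Sigma^Q}\ \prod_{i=1}^M\EQ_{s^i}(\sigma^i)\prod_{v\in Q}F_v(\sigma^1_v,\dots,\sigma^M_v).
\end{equation}
The algorithm is deterministic and takes time $2^{O(M+K)}$.
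\end{lemma}

For exponent vectors $a^1,\dots,a^M$, let $Z(a^1,\dots,a^M)$ denote the sum~\eqref{eq:value} with each $\EQ_{s^i}$ replaced by $W_{a^i}$.

\begin{lemma}[Evaluating One Term]\label{lem:term}
Each $Z(a^1,\dots,a^M)$ can be computed in time $2^{O(M\rho+M+K)}$, for arbitrary tables $F_v:\Sigma^M\to\{0,1\}$.
\end{lemma}

\paragraph{The $\Template$ Algorithm.}
\begin{enumerate}
\item Form the bundles and tables of Lemma~\ref{lem:bundles}.
\item Call $\Split(d)$.
\item For every tuple $(a^1,\dots,a^M)$ with $W_{a^i}\neq0$ and $\supp a^i\subseteq\supp s^i$ for all $i$, compute $Z(a^1,\dots,a^M)$ by Lemma~\ref{lem:term}.
\item Return the sum of these values.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:network} using Lemmas~\ref{lem:split}, \ref{lem:bundles} and~\ref{lem:term}]
The first property of the black box says that $\EQ_s=\sum_{\supp a\subseteq\supp s}W_a$. Hence $\Template$ returns the value of~\eqref{eq:value} in $\F$. It enumerates $2^{O(Md^2)}$ tuples, so its running time is $2^{O(M(\rho+d^2)+K)}$. We have $d^2=O(K/\sqrt d)$ and $MK\le2N+8^dB$. By Lemma~\ref{lem:split}, the time is within the first bound of the theorem over $\F_2$, and within the second over $\mathbb Q$. This proves the second part.

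For the first part, multiply each entry of each table $F_v$ by its own uniformly random bit, and evaluate~\eqref{eq:value} over $\F_2$. The result is a multilinear polynomial in the random bits. It has one monomial of degree $K$ for each nonzero term of the original sum. These monomials are distinct, because the table entries used by a term determine $\sigma^1,\dots,\sigma^M$. Thus the result is always $0$ if there is no solution, and is $1$ with probability at least $2^{-K}$ otherwise. Repeating $2^K$ times proves the first part.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:bundles}}

Orient the wires arbitrarily. Given a placement of the nodes in the cells, let $\mu(v,s)$ be the number of wires from cell $v$ to cell $v+s$, and let $M=\sum_{s\in Q}\max_v\mu(v,s)$.

Place the nodes uniformly and $4$-wise independently. Then $\mu(v,s)$ is a sum of $N$ indicators, each with mean $K^{-2}$. The indicators of two wires without a common node are independent, and each wire shares a node with at most $2B$ wires, itself included. So the variance of $\mu(v,s)$ is at most $2BN/K^2$. Bounding the largest deviation by the Euclidean norm of all $K$ deviations gives
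\[
\mathbb E\Bigl[\max_v\mu(v,s)\Bigr]\le\frac N{K^2}+\sqrt{\frac{2BN}{K}}\le\frac{2N}{K^2}+KB.
\]
Hence some placement has $M\le2N/K+K^2B$. We find one by trying every member of a $4$-wise independent family of size $\poly(N,K)$.

For each $s$, create $\max_v\mu(v,s)$ bundles with shift $s$. Assign the wires from $v$ to $v+s$ to distinct bundles with this shift. If such a wire is assigned to bundle $i$, its tail reads $x^i_v$ and its head reads $y^i_{v+s}$. Let $F_v$ equal $1$ exactly when all nodes in cell $v$ accept, and $x^i_v=0$ for every bundle $i$ that has no wire leaving $v$. The nonzero terms of~\eqref{eq:value} are then in bijection with the solutions. Each table has $4^M$ entries and $N\le MK$, so the time is $2^{O(M+K)}$. \qed

\subsection{Proof of Lemma~\ref{lem:term}}

We may assume that every $W_{a^i}$ is nonzero. We first choose a tree of cuts, and then run a dynamic program over it. The second step is the hierarchical tensor representation of~\cite{HK09}.

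\paragraph{Choosing the Tree.}
Sort the coordinates $j\in[d]$ by increasing value of $\sum_ia^i_j$, and let $L_\ell$ consist of the first $\ell$ of them. The $L_\ell$-subcubes, for $0\le\ell\le d$, form a binary tree whose root is $Q$ and whose leaves are the cells. Put $R_C=\prod_i\rk_C(W_{a^i})$. We claim that
\begin{equation}\label{eq:width}
R_C\le2^{M\rho}\qquad\text{for every subcube $C$ in the tree.}
\end{equation}
At the root, $R_Q=1$. Let $C$ have depth $\ell\ge1$. The choice of order gives $\sum_ia^i(L_\ell)\le\ell MD/d$. Since $\phi_\ell$ is concave and nondecreasing,
\[
\log R_C\le\sum_{i=1}^M\phi_\ell\bigl(a^i(L_\ell)\bigr)\le M\,\phi_\ell(\ell D/d).
\]
Also, each of the $M$ matrices has $4^{|C|}$ rows, so $\log R_C\le M\cdot2K/2^\ell$. This proves~\eqref{eq:width}.

\paragraph{The Dynamic Program.}
Let $S_{i,C}$ be the column space of the matrix of $W_{a^i}$ across $C$. It is a space of functions of $\sigma_C$. Choose a basis $\beta_{i,C,1},\beta_{i,C,2},\dots$ among the columns.

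Suppose that $C$ has children $C_0$ and $C_1$. View $\beta_{i,C,r}$ as a matrix indexed by $\sigma_{C_0}$ and $\sigma_{C_1}$. Its columns lie in $S_{i,C_0}$ and its rows lie in $S_{i,C_1}$. Therefore it belongs to $S_{i,C_0}\otimes S_{i,C_1}$, and there are coefficients with
\begin{equation}\label{eq:nested}
\beta_{i,C,r}=\sum_{r',r''}\kappa_{i,C}(r,r',r'')\,\beta_{i,C_0,r'}\otimes\beta_{i,C_1,r''}.
\end{equation}
For a tuple $\mathbf r=(r_1,\dots,r_M)$ of basis indices, define
\[
T_C(\mathbf r)=\sum_{\sigma^1,\dots,\sigma^M\in\Sigma^C}\ \prod_{i=1}^M\beta_{i,C,r_i}(\sigma^i)\prod_{v\in C}F_v(\sigma^1_v,\dots,\sigma^M_v).
\]
At a leaf we evaluate this sum directly. At an internal subcube, \eqref{eq:nested} gives
\[
T_C(\mathbf r)=\sum_{\mathbf r',\mathbf r''}T_{C_0}(\mathbf r')\,T_{C_1}(\mathbf r'')\prod_{i=1}^M\kappa_{i,C}(r_i,r'_i,r''_i).
\]
At the root, the only basis element of $S_{i,Q}$ is $W_{a^i}$ itself. So the single entry of $T_Q$ is $Z(a^1,\dots,a^M)$.

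\paragraph{Running Time.}
Each $W_{a^i}$ has $4^K$ entries, so Gaussian elimination finds all bases and coefficients in time $M\,2^{O(K)}$. A leaf costs $O(M4^MR_C)$ field operations, and an internal subcube costs $O(MR_CR_{C_0}R_{C_1})$. Over $\mathbb Q$, the entries of $T_C$ are integers with $M\,2^{O(K)}$ bits, and each $\kappa_{i,C}$ has numerators and a common denominator of $2^{O(K)}$ bits. Hence an operation takes time $\poly(M)2^{O(K)}$, and the lemma follows from~\eqref{eq:width}. \qed

\section{Application: Counting Copies of a Pattern}\label{sec:application}

A \emph{constraint system on $H$} consists of a set $U_p$ with $1\le|U_p|\le n$ for each vertex $p$, and a relation $R_{pq}\subseteq U_p\times U_q$ for each edge $pq$. A solution is a tuple in $\prod_pU_p$ that satisfies every relation.

\begin{lemma}\label{lem:encode}
In time $k\cdot n^{O(1)}$, a constraint system on $H$ can be converted into a network with the same number of solutions, where
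\[
N\le\sum_p\deg(p)\,(\log|U_p|+1)\le2k(\log n+1)\qquad\text{and}\qquad B\le4(\log n+1).
\]
\end{lemma}

\begin{proof}
Create a node for each vertex and each edge of $H$. For each vertex $p$, form a path that starts at the node of $p$ and visits the nodes of all edges at $p$. Replace each step of this path by $\lfloor\log|U_p|\rfloor+1$ parallel wires. Give each element of $U_p$ one code of this length, and let the node of $p$ accept exactly these codes. The node of an edge $pq$ sees one or two strings for each of $p$ and $q$. It accepts if strings for the same vertex agree and the encoded pair lies in $R_{pq}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider the $h$-partite hypergraph whose parts are copies of $V(G)$ and whose hyperedges are the injective homomorphisms from $H$ to $G$. It has $t\cdot|\mathrm{Aut}(H)|$ hyperedges, so it suffices to implement the oracle of Theorem~\ref{thm:dlm}.

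Given a query $(U_p)_p$, we use color-coding~\cite{AYZ95}. Color each vertex of $G$ by a uniformly random vertex of $H$, and keep in $U_p$ only the vertices of color $p$. If a set becomes empty, this trial reports nothing. Otherwise, let $R_{pq}$ be the adjacency relation of $G$. Every solution of this constraint system is an injective homomorphism, and any fixed hyperedge in the query survives with probability $h^{-h}$.

Apply Lemma~\ref{lem:encode} and the first part of Theorem~\ref{thm:network}, with
\begin{equation}\label{eq:d}
d=\max\{2,\lfloor\tfrac14\log k\rfloor\}.
\end{equation}
Then $8^d=O(k^{3/4})$, and so $N/\sqrt d+8^dB=O(k\log n/\sqrt{\log k})$. One trial therefore takes time $n^{O(k/\sqrt{\log k})}$. It has no false positives, and detects an existing hyperedge with probability at least $h^{-h}/2$.

With $O(h^h\log(nT))$ trials per query, all $T$ queries are answered correctly with probability at least $1-1/(2n^2)$. The total failure probability is at most $1/(2n^2)+1/n^4\le1/n^2$. We may assume $\eps\ge n^{-h}$, since otherwise exhaustive search is fast enough. The total number of trials is then $O_H(\eps^{-2}n)$.
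\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sensitive}]
We use the same oracle, now with Theorem~\ref{thm:cev}. For a query with $\prod_p|U_p|=\mu$, Lemma~\ref{lem:encode} gives $N\le\Delta(\log\mu+h)$. By Theorem~\ref{thm:network}, a trial takes time
\[
O_H\bigl(\mu^{O(\Delta/\sqrt d)}\,n^{O(8^d)}\bigr).
\]
Choose a constant $d=O(\Delta^2/\delta^2)$ for which the exponent of $\mu$ is at most $\delta$. There are polylogarithmically many trials, and each has $\mu=\tilde O(n^h/\max\{t,1\})$. All polylogarithmic factors together are $O_H(n)$, so the theorem holds with $c_0=O(8^d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Lemma~\ref{lem:encode} and the second part of Theorem~\ref{thm:network}, with $d$ as in~\eqref{eq:d}, count the solutions of any system of at most $k$ binary constraints within the stated time. In particular, they count the homomorphisms to $G$ from any pattern with at most $k$ edges. By M\"obius inversion~\cite[Section 5.2]{Lov12}, the number of injective homomorphisms from $H$ to $G$ is
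\[
\sum_{\mathcal P}\ \hom(H/\mathcal P,G)\prod_{P\in\mathcal P}(-1)^{|P|-1}(|P|-1)!,
\]
where $\mathcal P$ ranges over the partitions of $V(H)$. Each quotient $H/\mathcal P$ has at most $k$ edges, and quotients with a loop contribute zero. Dividing by $|\mathrm{Aut}(H)|$ gives $t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sat}]
Introduce a Boolean variable for every gate and every input that is read. Add a constraint on at most three variables for every gate, and one that sets the output to $1$. Connecting the occurrences of each variable by a path, as in Lemma~\ref{lem:encode}, gives a network with $N=O(m)$ and $B=O(1)$. Apply the first part of Theorem~\ref{thm:network} with $d=\max\{2,\lfloor\frac14\log m\rfloor\}$.
\end{proof}

\section{Implementing the Black Box Modulo Two}\label{sec:two}

This section proves the first part of Lemma~\ref{lem:split}, in the following form.

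\begin{theorem}\label{thm:two}
The black box can be implemented over $\F_2$ with $D=K^2/4$ and $\phi_\ell(w)=4\sqrt{w/2^{\ell-1}}+O(d^2)$.
\end{theorem}

Since $\ell\le2^{\ell-1}$, the resulting width is at most $4\sqrt{D/d}+O(d^2)=2K/\sqrt d+O(d^2)=O(K/\sqrt d)$.

\paragraph{The Polynomial.}
Let $\Omega=Q\times\F_2=\F_2^{d+1}$. Encode $\sigma=(x_v,y_v)_{v\in Q}$ by the set
\[
I=\{(v,0):x_v=1\}\cup\{(v,1):y_v=0\}\subseteq\Omega.
\]
For $s\in Q$, put $\hat s=(s,1)$. Then $\EQ_s(\sigma)=1$ if and only if $I$ contains exactly one point from each of the $K$ pairs $\{u,u+\hat s\}$.

For $\xi\in\Omega$, define
\[
\lambda_\xi=\xi_1z_1+\dots+\xi_dz_d+\xi_{d+1}\in\F_2[z].
\]
The map $\xi\mapsto\lambda_\xi$ is additive and injective. If $|I|\ne K$, set $W(z;I)=0$. If $|I|=K$, set
\begin{equation}\label{eq:W}
W(z;I)=\prod_{\xi\in\Omega\setminus\{0\}}\lambda_\xi^{\,b_\xi^2},\qquad\text{where}\quad b_\xi=\bigl|\{u\in I:\xi\cdot u=0\}\bigr|-K/2\in\mathbb Z.
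\end{equation}
Factors with exponent zero are equal to $1$.

\begin{claim}\label{claim:values}
The degree of $W$ is at most $K^2/4$, and $W(s;I)=\EQ_s(\sigma)$ for every $s\in Q$.
\end{claim}

\begin{proof}
If $|I|\ne K$, both sides are zero. Assume $|I|=K$, and let $\widehat I(\xi)=\sum_{u\in I}(-1)^{\xi\cdot u}\in\mathbb Z$. Then $\widehat I(0)=K$, and $\widehat I(\xi)=2b_\xi$ for $\xi\ne0$. Parseval's identity gives $\sum_\xi\widehat I(\xi)^2=|\Omega|\,|I|=2K^2$. Hence $\sum_{\xi\ne0}b_\xi^2=K^2/4$, which bounds the degree.

At $z=s$ we have $\lambda_\xi=\xi\cdot\hat s$. So $W(s;I)=1$ if $b_\xi=0$ for all nonzero $\xi$ orthogonal to $\hat s$, and $W(s;I)=0$ otherwise. Summing over the $K$ vectors orthogonal to $\hat s$,
\[
\sum_{\xi\cdot\hat s=0}\widehat I(\xi)^2=K\cdot\bigl|\{(u,u')\in I^2:u+u'\in\{0,\hat s\}\}\bigr|=K^2+K\cdot\bigl|\{u\in I:u+\hat s\in I\}\bigr|.
\]
The term $\xi=0$ contributes $K^2$. Thus $W(s;I)=1$ exactly when $I$ contains no complete pair $\{u,u+\hat s\}$. As $|I|=K$, this means that $I$ contains one point from each pair.
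\end{proof}

The rank bound rests on the following product formula, which we prove in Section~\ref{sec:vandermonde}. Define
\[
\alpha_0=0,\qquad \alpha_u=\prod_{\xi\ne0,\ \xi\cdot u=0}\lambda_\xi\quad(u\in\Omega\setminus\{0\}),\qquad \Van(J)=\prod_{\{u,u'\}\in\binom J2}(\alpha_u+\alpha_{u'}).
\]

\begin{lemma}[Vandermonde Form]\label{lem:vandermonde}
For all $u,u'\in\Omega$ we have $\alpha_u+\alpha_{u'}=\alpha_{u+u'}$. Moreover, there is a nonzero $\Gamma\in\F_2[z]$ such that $\Van(I)=\Gamma\cdot W(z;I)$ for every $I$ of size $K$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:two} using Lemma~\ref{lem:vandermonde}]
There are $4^K$ sets $I$, and each product~\eqref{eq:W} can be expanded in time $2^{O(d^2)}$. So $W$ is computed in time $2^{O(K)}$. By Claim~\ref{claim:values}, only the rank bound remains.

Fix an $L$-subcube $C$ with $|L|=\ell\ge1$, and an integer $w\le D$. Put $q=2^{\ell-1}$ and $\hat C=C\times\F_2$. The restriction $\sigma_C$ corresponds to $A=I\cap\hat C$, and $\sigma_{Q\setminus C}$ corresponds to $A'=I\setminus\hat C$. Replace $z_j$ by $\tau z_j$ for $j\in L$. We work with Laurent series in $\tau$ over $\F_2(z)$, and write $\ord$ for the order in $\tau$.

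\medskip\noindent\emph{Step 1: the orders of the $\alpha_u$.}
For $\xi\ne0$, the order of $\lambda_\xi$ is $1$ if $\supp\xi\subseteq L$, and $0$ otherwise. So for $u\neq0$, the order of $\alpha_u$ is the number of nonzero vectors supported in $L$ that are orthogonal to $u$. This number is $2q-1$ if $u$ vanishes on $L$, and $q-1$ otherwise.

Fix $u_0\in\hat C$ and put $\gamma_u=\tau^{1-q}\alpha_{u+u_0}$. Then
\begin{equation}\label{eq:orders}
\ord\gamma_u\ge q\quad(u\in\hat C),\qquad\ord\gamma_u=0\quad(u\notin\hat C).
\end{equation}
By additivity, $\alpha_u+\alpha_{u'}=\tau^{q-1}(\gamma_u+\gamma_{u'})$.

\medskip\noindent\emph{Step 2: separating the two sides.}
Fix $r\in\{0,\dots,K\}$ and consider the sets with $|A|=r$ and $|A'|=K-r$. By Lemma~\ref{lem:vandermonde},
\begin{equation}\label{eq:factor}
W(z;A\cup A')=g(A)\,g'(A')\prod_{u'\in A'}\prod_{u\in A}\Bigl(1+\frac{\gamma_u}{\gamma_{u'}}\Bigr),
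\end{equation}
where
\[
g(A)=\Van(A),\qquad g'(A')=\Gamma^{-1}\Van(A')\prod_{u'\in A'}(\tau^{q-1}\gamma_{u'})^r.
\]
The left side of~\eqref{eq:factor} is a polynomial in $\tau$, and the double product has order $0$ by~\eqref{eq:orders}. Hence $\ord g(A)+\ord g'(A')\ge0$ for \emph{every} pair $(A,A')$ of these sizes. Let $\nu=\min_A\ord g(A)$, and replace $g$ by $\tau^{-\nu}g$ and $g'$ by $\tau^\nu g'$. Both now take values in $\F_2(z)[[\tau]]$. Extend them by zero to sets of other sizes.

\medskip\noindent\emph{Step 3: expanding the double product.}
Let $\mathsf e_j(A)$ be the $j$th elementary symmetric polynomial in $(\gamma_u)_{u\in A}$. For an integer partition $\pi$, put $\mathsf e_\pi(A)=\prod_i\mathsf e_{\pi_i}(A)$, and let $\mathsf m_\pi(A')$ be the monomial symmetric polynomial of type $\pi$ in $(\gamma_{u'}^{-1})_{u'\in A'}$. Then
\[
\prod_{u'\in A'}\prod_{u\in A}\Bigl(1+\frac{\gamma_u}{\gamma_{u'}}\Bigr)=\prod_{u'\in A'}\sum_{j\ge0}\mathsf e_j(A)\,\gamma_{u'}^{-j}=\sum_\pi\mathsf e_\pi(A)\,\mathsf m_\pi(A').
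\]
The last equality groups the terms by the multiset of positive indices $j$ that they use. It is the dual Cauchy identity~\cite[Section I.4]{Mac95}.

By~\eqref{eq:orders}, $\ord\mathsf e_\pi(A)\ge q|\pi|$ and $\ord\mathsf m_\pi(A')\ge0$. So modulo $\tau^{w+1}$, only partitions of size at most $w/q$ contribute to~\eqref{eq:factor}. Each contributes one product across $C$, namely $(g\,\mathsf e_\pi)(A)\cdot(g'\mathsf m_\pi)(A')$.

\medskip
Summing over $r$, we have written $W$ modulo $\tau^{w+1}$ as a sum of at most $(K+1)(w+1)2^{4\sqrt{w/q}}$ products across $C$. Claim~\ref{claim:extract} gives $\log\rk_C(W_a)\le4\sqrt{w/q}+O(d^2)$ whenever $a(L)=w$ and $W_a\neq0$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:vandermonde}}\label{sec:vandermonde}

The additivity of $\alpha$ is a form of the classical identities of Moore~\cite{Moo96} and Ore~\cite{Ore33}. We include a proof.

For a subspace $S\subseteq\Omega$, let $P_S(X)=\prod_{\xi\in S}(X+\lambda_\xi)$. This polynomial is additive in $X$. Indeed, $P_{\{0\}}(X)=X$, and if $P_S$ is additive and $\eta\notin S$, then
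\[
P_{S+\langle\eta\rangle}(X)=P_S(X)\,P_S(X+\lambda_\eta)=P_S(X)^2+P_S(\lambda_\eta)\,P_S(X),
\]
which is additive in characteristic two.

The identity $\alpha_u+\alpha_{u'}=\alpha_{u+u'}$ is immediate unless $u$ and $u'$ are distinct and nonzero. In that case, let $S$ be the subspace orthogonal to both. Choose $\eta,\eta'$ with
\[
(\eta\cdot u,\ \eta\cdot u')=(0,1),\qquad(\eta'\cdot u,\ \eta'\cdot u')=(1,0).
\]
The hyperplanes orthogonal to $u$, $u'$ and $u+u'$ are the unions of $S$ with $S+\eta$, $S+\eta'$ and $S+\eta+\eta'$, respectively. With $\theta=\prod_{\xi\in S\setminus\{0\}}\lambda_\xi$, we get
\[
\alpha_u+\alpha_{u'}=\theta P_S(\lambda_\eta)+\theta P_S(\lambda_{\eta'})=\theta P_S(\lambda_{\eta+\eta'})=\alpha_{u+u'}.
\]

Now let $|I|=K$. By additivity, $\Van(I)$ is the product of $\alpha_{u+u'}$ over the pairs in $I$. It contains one factor $\lambda_\xi$ for each pair with $\xi\cdot u=\xi\cdot u'$. The number of these pairs is
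\[
\binom{K/2+b_\xi}{2}+\binom{K/2-b_\xi}{2}=\frac{K^2}4-\frac K2+b_\xi^2.
\]
The lemma follows with $\Gamma=\prod_{\xi\ne0}\lambda_\xi^{K^2/4-K/2}$. \qed

\section{Implementing the Black Box Over the Integers}\label{sec:integers}

This section proves the second part of Lemma~\ref{lem:split}.

\begin{theorem}\label{thm:integers}
The black box can be implemented over $\mathbb Q$ with $D=\lfloor3K\sqrt d\rfloor$ and $\phi_\ell(w)=2w\log d+6K/d+O(d^2)$.
\end{theorem}

For $\ell\le\log d$ we have $\phi_\ell(\ell D/d)=O(K\log^2d/\sqrt d)$. For $\ell>\log d$ we have $2K/2^\ell<2K/d$. So the width is $O(K\log^2d/\sqrt d)$.

\paragraph{The Polynomial.}
Define $K\times K$ matrices, with rows and columns indexed by $Q$, by
\[
P(z)=\bigotimes_{j=1}^d\begin{pmatrix}1&z_j\\0&1\end{pmatrix},\qquad
\Pi(z)=P(z)\,P(-z)^{\mathsf T}P(z)=\bigotimes_{j=1}^d\begin{pmatrix}1-z_j^2&2z_j-z_j^3\\-z_j&1-z_j^2\end{pmatrix}.
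\]
Encode $\sigma$ by $X=\{v:x_v=1\}$ and $Y=\{v:y_v=1\}$, and set
\[
W(z;\sigma)=\bigl(\det\Pi(z)[X,Y]\bigr)^2.
\]
Here the empty minor is $1$, and a non-square minor is $0$. Because of the square, $W$ does not depend on how $Q$ is ordered.

\begin{claim}\label{claim:degree}
The degree of $W$ is at most $3K\sqrt d$.
\end{claim}

\begin{proof}
Let $|v|$ denote Hamming weight. Each nonzero entry $P(z)[u,v]$ is a monomial of degree $|v|-|u|$. So a nonzero minor $\det P(z)[X,Y]$, for which necessarily $|X|=|Y|$, has degree
\[
\sum_{v\in Y}\Bigl(|v|-\frac d2\Bigr)-\sum_{u\in X}\Bigl(|u|-\frac d2\Bigr)\le\sum_{v\in Q}\Bigl||v|-\frac d2\Bigr|\le\frac{K\sqrt d}2.
\]
The last step is Cauchy--Schwarz, since $|v|$ has variance $d/4$. By the Cauchy--Binet formula, every minor of $\Pi(z)$ has degree at most $3K\sqrt d/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integers}]
All minors can be computed in time $2^{O(K)}$, in order of size, by expansion along a row. The $j$th factor of $\Pi(z)$ is the identity at $z_j=0$, and is $\bigl(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\bigr)$ at $z_j=1$. Thus $\Pi(s)$ is a signed permutation matrix supported on the positions $(v,v+s)$, and
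\[
W(s;\sigma)=[\,Y=X+s\,]=\EQ_s(\sigma).
\]

For the rank bound, fix an $L$-subcube $C$ and an integer $w\le D$. Replace $z_j$ by $\tau z_j$ for $j\in L$, and order $Q$ so that $C$ comes first. An entry $\Pi[u,v]$ is divisible by $\tau$ whenever $u$ and $v$ differ in a coordinate of $L$. Hence $\Pi=\Pi_0+\tau\Pi_1$, where both matrices have polynomial entries and $\Pi_0$ is block diagonal with blocks $C$ and $Q\setminus C$. The expansion of the determinant of a sum gives
\begin{equation}\label{eq:laplace}
\det\Pi[X,Y]=\sum_{\substack{X'\subseteq X,\ Y'\subseteq Y\\|X'|=|Y'|}}(-1)^{\chi}\,\tau^{|X'|}\det\Pi_1[X',Y']\,\det\Pi_0[X\setminus X',\,Y\setminus Y'],
\end{equation}
where
\[
\chi=\sum_{u\in X'}|\{v\in X:v\le u\}|+\sum_{u\in Y'}|\{v\in Y:v\le u\}|.
\]

Fix $X',Y'\subseteq Q$, and regard the corresponding term as a function of $(X,Y)$. It is a product across $C$, for four reasons:
\begin{itemize}
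\item the conditions $X'\subseteq X$ and $Y'\subseteq Y$ can be checked separately on the two sides;
\item $\chi$ is a sum of contributions from the two sides;
\item $\det\Pi_1[X',Y']$ does not depend on $(X,Y)$;
\item a minor of $\Pi_0$ is the product of the corresponding minors of its two blocks.
\end{itemize}

Squaring~\eqref{eq:laplace} expresses $W$ as a sum of products across $C$, indexed by quadruples of subsets of $Q$. Modulo $\tau^{w+1}$, only quadruples of total size at most $2w$ contribute. Their number is at most
\[
\sum_{i\le2w}\binom{4K}i\le d^{2w}\Bigl(1+\frac1d\Bigr)^{4K}\le2^{2w\log d+6K/d}.
\]
Claim~\ref{claim:extract} completes the proof.
\end{proof}

\section{A Lower Bound for Coordinate Cuts}\label{sec:lower}

Call a function of $(\sigma^1,\dots,\sigma^M)$ a \emph{coordinate product} if, for some $j$, it is a function of the bits in the cells with $v_j=0$ times a function of the bits in the cells with $v_j=1$. By Theorem~\ref{thm:two} and~\eqref{eq:width}, every product of $M$ bundles is a sum over $\F_2$ of at most $2^{(2+o(1))MK/\sqrt d}$ coordinate products, as $d\to\infty$. This exponent is optimal up to a constant factor.

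\begin{theorem}\label{thm:lower}
Let $d\ge3$ be odd, and let $s=(1,\dots,1)$. Over any field, if $\prod_{i=1}^M\EQ_s(\sigma^i)$ is a sum of $R$ coordinate products, then
\[
\log R\ \ge\ 2M\binom{d-1}{(d-1)/2}=\bigl(\sqrt{2/\pi}+o(1)\bigr)\frac{MK}{\sqrt d}.
\]
\end{theorem}

\begin{proof}
Let $A=\{v:|v|<d/2\}$ and $b=\binom{d-1}{(d-1)/2}$. Each of the $MK$ wires has exactly one end in $A$. So the matrix of $\prod_i\EQ_s(\sigma^i)$ across $A$ is a permutation matrix, of rank $2^{MK}$.

Consider a product across $S=\{v:v_j=0\}$. Counting the layers of the $(d-1)$-dimensional cube gives
\[
|S\setminus A|=|A\setminus S|=\tfrac12\,(K/2-b).
\]
Each cell holds $2M$ bits. Across $A$, the factor on $S$ therefore has rank at most $4^{M|S\setminus A|}$, and the other factor has rank at most $4^{M|A\setminus S|}$. The product has rank at most $2^{MK-2Mb}$. By subadditivity of rank, $R\ge2^{2Mb}$.
\end{proof}

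Theorem~\ref{thm:lower} concerns only this class of decompositions, and is not a lower bound on running time. Whether every $k$-edge pattern can be approximately counted in time $n^{O(k^{1-\delta})}$, for some constant $\delta>0$, is not settled here.

\begin{thebibliography}{ALPPW26}
\addcontentsline{toc}{section}{Bibliography}

\bibitem[ALPPW26]{ALPPW26} J.~Alman, B.~Li, N.~Pant, K.~Pratt, and R.~Williams. Finding hypercliques faster than brute force. arXiv:2611.05082, 2026.

\bibitem[Ant26]{Ant26} Anthropic. Announced refutation of the Exponential Time Hypothesis, 2026. As cited in~\cite{ALPPW26}.

\bibitem[Apo76]{Apo76} T.~M. Apostol. \emph{Introduction to Analytic Number Theory}. Springer, 1976.

\bibitem[AYZ95]{AYZ95} N.~Alon, R.~Yuster, and U.~Zwick. Color-coding. \emph{J. ACM}, 42(4), 1995.

\bibitem[CDM17]{CDM17} R.~Curticapean, H.~Dell, and D.~Marx. Homomorphisms are a good basis for counting small subgraphs. In \emph{STOC}, 2017.

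\bibitem[CEV24]{CEV24} K.~Censor-Hillel, T.~Even, and V.~Vassilevska Williams. Fast approximate counting of cycles. arXiv:2409.19292, 2024.

\bibitem[CEV25]{CEV25} K.~Censor-Hillel, T.~Even, and V.~Vassilevska Williams. Output-sensitive approximate counting via a measure-bounded hyperedge oracle, or: How asymmetry helps estimate $k$-clique counts faster. arXiv:2503.21655, 2025.

\bibitem[CIMY26]{CIMY26} T.~M. Chan, R.~Itakura, Z.~Ma, and Y.~Yu. The 3-uniform hyperclique hypothesis is false. arXiv:2611.06813, 2026.

\bibitem[CLP17]{CLP17} E.~Croot, V.~F. Lev, and P.~P. Pach. Progression-free sets in $\mathbb Z_4^n$ are exponentially small. \emph{Ann. of Math.}, 185(1), 2017.

\bibitem[DLM22]{DLM22} H.~Dell, J.~Lapinskas, and K.~Meeks. Approximately counting and sampling small witnesses using a colorful decision oracle. \emph{SIAM J. Comput.}, 51(4), 2022.

\bibitem[FG04]{FG04} J.~Flum and M.~Grohe. The parameterized complexity of counting problems. \emph{SIAM J. Comput.}, 33(4), 2004.

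\bibitem[Fis26]{Fis26} N.~Fischer. The hyperclique hypothesis is false. arXiv:2611.03880, 2026.

\bibitem[Gas26]{Gas26} S.~Gaspers. Path decompositions of sparse graphs via Gaussian sweeps and faster exponential algorithms. arXiv:2611.05146, 2026.

\bibitem[HK09]{HK09} W.~Hackbusch and S.~K\"uhn. A new scheme for the tensor representation. \emph{J. Fourier Anal. Appl.}, 15(5), 2009.

\bibitem[Hru24]{Hru24} P.~Hrube\v{s}. A subquadratic upper bound on sum-of-squares composition formulas. In \emph{CCC}, 2024.

\bibitem[JMN26]{JMN26} A.~Jabal Ameli, N.~Mohrin, and J.~Nederlof. Counting 6-cliques in $O(n^{5.97})$ time and $O(\log n)$ space. arXiv:2611.24750, 2026.

\bibitem[Lov12]{Lov12} L.~Lov\'asz. \emph{Large Networks and Graph Limits}. American Mathematical Society, 2012.

\bibitem[Mac95]{Mac95} I.~G. Macdonald. \emph{Symmetric Functions and Hall Polynomials}. Oxford University Press, second edition, 1995.

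\bibitem[Mar10]{Mar10} D.~Marx. Can you beat treewidth? \emph{Theory of Computing}, 6, 2010.

\bibitem[Moo96]{Moo96} E.~H. Moore. A two-fold generalization of Fermat's theorem. \emph{Bull. Amer. Math. Soc.}, 2, 1896.

\bibitem[Ope26]{Ope26} OpenAI. The Exponential Time Hypothesis is false. Preprint, \url{https://github.com/openai/math}, October 2026.

\bibitem[Ore33]{Ore33} O.~Ore. On a special class of polynomials. \emph{Trans. Amer. Math. Soc.}, 35, 1933.

\bibitem[T\v{e}t22]{Tet22} J.~T\v{e}tek. Approximate triangle counting via sampling and fast matrix multiplication. In \emph{ICALP}, 2022.

\end{thebibliography}

\end{document}
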